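\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[$D$--modules on simply connected varieties]{$D$--modules on
simply connected varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth connected variety with trivial \'etale
fundamental group over an algebraically closed field $k$ of
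characteristic $p>0$. If $X$ is projective, then every
$\cO_X$-coherent $D_X$--module is trivial, as was conjectured by
Gieseker and proved by Esnault and Mehta. Esnault asked whether this
remains true for quasi-projective $X$. We show that it is false over
every such field $k$. In our example even
$\Ext^1_{D_X}(\cO_X,\cO_X)$ has infinite dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, let
$X$ be a smooth connected quasi-projective variety over $k$, and let
$D_X$ be its sheaf of $k$-linear differential operators. Frobenius
descent identifies a $D_X$--module with a sequence of
$\cO_X$--modules $E_0,E_1,\dots$ together with isomorphisms
$F^*E_{n+1}\cong E_n$. The constant sequences are Lyubeznik's unit
$F$--modules \cite{Ly}, and these have strong finiteness properties.
For instance, when $X=\Spec R$, \`Alvarez Montaner, Blickle and
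Lyubeznik \cite{ABL} showed that $1/f$ generates the $D_R$--module
$R_f$, and more generally that a finitely generated unit $F$--module
is generated over $D_R$ by any of its roots. One would like to know to
what extent unit $F$--modules govern all $D$--modules. Since the
$\cO_X$-coherent unit $F$--modules are the mod $p$ representations of
the \'etale fundamental group $\pi_1(X)$, the first test is this:
{\it If $\pi_1(X)=1$, is every $\cO_X$-coherent $D_X$--module a direct
sum of copies of $\cO_X$?}

Over the complex numbers the answer is yes for modules with regular
singularities, by the theorem of Malcev and Grothendieck (see
\cite[\S2]{Es}). It is no in general, because of the exponential
function on the affine line. This example disappears in characteristic
$p$, where $\pi_1$ detects wild ramification and a simply connected
variety has no nonconstant functions.

In characteristic $p$ a positive answer for projective $X$ was
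conjectured by Gieseker \cite{Gi} and proved by Esnault and Mehta
\cite{EM}. Langer and Zhang \cite{LZ} recently extended this theorem
to normal proper varieties. The quasi-projective case was raised by
Esnault \cite[Questions 3.2]{Es}, and the results so far have been
affirmative. Kindler \cite{Ki} treated regular singular modules with
abelian monodromy. Esnault and Srinivas \cite{ES} treated all modules
when $k=\overline{\FF}_p$ and $X$ has a normal projective
compactification with boundary of codimension at least two.

We show that the answer in general is negative.

\begin{theorem}\label{main}
Let $k$ be any algebraically closed field of characteristic $p>0$.
There is a smooth connected quasi-projective variety $X$ over $k$ such
that $\pi_1(X)=1$ and the image of
\[
\Ext^1_{D_X}(\cO_X,\cO_X)\longrightarrow H^1(X,\cO_X)
\]
has infinite dimension. In particular $X$ carries $\cO_X$-coherent
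$D_X$--modules of rank two that are nontrivial even as vector bundles.
\end{theorem}

The elementary argument of \cite[Thm.~3.7]{ABL} rests on the fact that
taking Frobenius roots divides degrees by $p$, so that successive
roots remain in a vector space of finite dimension. A boundedness
statement is likewise what allows Esnault and Mehta to pass from an
arbitrary sequence $(E_n)$ to a periodic one. We construct cohomology
classes whose successive Frobenius roots exist and are linearly
independent. They form a free module over a ring of rational functions
in one variable, on which a power of Frobenius acts as multiplication
by a nonconstant unit. Most of the work goes into showing that the
construction creates no \'etale covers that cannot be removed.

Section 2 fixes notation and recalls the standard facts that we use.

In Section 3 we write down a one-parameter family of rank two bundles
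on a projective curve $Y$ whose general member is fixed by a power of
Frobenius. Families of this kind were found by Laszlo \cite{La}, and
they also arise from the $\mathcal D$-elliptic sheaves of Laumon,
Rapoport and Stuhler \cite{LRS}. We need an explicit one whose
cohomology can be computed.

In Section 4 we turn this family into a family of affine spaces
$U\to Y$, using the construction that attaches a $t$-module to one of
Anderson's $t$-motives \cite{An}. We then study the Frobenius action
on $H^1(U,\cO_U)$ (Theorem \ref{cohomology}). The cohomology of
sheaves of this type is the subject of \cite{BP}, but our arguments do
not depend on that theory.

In Section 5 we prove a K\"unneth formula for $\pi_1(U\times U)$. It
allows us to use the classical fact that symmetric squares abelianize
fundamental groups, and Theorem \ref{main} follows. We end with a
consequence for local cohomology (Corollary \ref{local}).

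\section{Frobenius actions, $D$--modules and \'etale covers}

This section is expository. We write $F$ for the absolute Frobenius
and for its action on cohomology. An element $c$ is \emph{periodic}
for an operator $\varphi$ if $\varphi^r(c)=c$ for some $r\geq1$.

\subsection{Frobenius descent}
Let $X$ be smooth and connected over $k$. By a theorem of Katz
\cite[Thm.~1.3]{Gi}, the category of $\cO_X$-coherent $D_X$--modules
is equivalent to the category of sequences of vector bundles
$(E_n)_{n\geq0}$ with isomorphisms $F^*E_{n+1}\cong E_n$; compare
\cite[\S2.2]{ABL}. The underlying bundle is $E_0$. Such sequences are
also called stratified bundles.

\begin{lemma}\label{extension}
Suppose that $H^0(X,\cO_X)=k$ and that $V\subseteq H^1(X,\cO_X)$ is a
subspace with $F^e(V)=V$ for some $e\geq1$. Then every $c\in V$ is the
class of an extension of $D_X$--modules $0\to\cO_X\to E\to\cO_X\to0$.
If $c\neq0$, the vector bundle $E$ is not trivial.
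\end{lemma}

\begin{proof}
There are classes $c_n\in H^1(X,\cO_X)$ with $c_0=c$ and
$F(c_{n+1})=c_n$. If $E_n$ is the extension with class $c_n$, then
$F^*E_{n+1}$ and $E_n$ are isomorphic as extensions. A choice of such
isomorphisms gives $E$. If $c\neq0$, then $\dim_k H^0(X,E)=1$.
\end{proof}

\subsection{\'Etale covers}
Removing a closed subset of codimension at least two from a smooth
variety changes neither $\pi_1$ \cite[X, 3.3]{SGA1} nor $H^0(\cO)$,
and it induces an injection on $H^1(\cO)$. The fundamental group of a
normal variety is a quotient of the Galois group of its function
field. If $Z$ and $S$ are connected schemes of finite type over $k$
and $Z$ is proper, then $\pi_1(Z\times S)=\pi_1(Z)\times\pi_1(S)$
\cite[X, 1.7]{SGA1}. Finally, if $H^0(X,\cO_X)=k$, the Artin--Schreier
sequence identifies $H^1_{\text{\'et}}(X,\ZZ/p)$ with the set of
$F$-fixed elements of $H^1(X,\cO_X)$.

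\subsection{The algebra of a module with Frobenius action}\label{algebra}
Let $Y$ be a scheme of characteristic $p$, let $M$ be a locally free
$\cO_Y$--module of finite or countable rank, and let
$\varphi:M\to M$ be a $p^e$-linear map. Put
\[
\cR=\cR(M)=\Sym_{\cO_Y}(M)/(v^{p^e}-\varphi(v) : v\in M).
\]
If $(v_i)$ is a local basis of $M$, the elements
$v_i^{p^e}-\varphi(v_i)$ generate the ideal of relations. Their
leading monomials are pairwise coprime, so they form a Gr\"obner
basis. Hence the monomials in the $v_i$ with all exponents less than
$p^e$ form a local basis of $\cR$. In particular $M\subseteq\cR$. We
write $\varphi$ also for the $p^e$-th power map of $\cR$.

The scheme $\Spec\cR$ is a commutative group scheme over $Y$. Its
points over a geometric point $\Spec\Omega\to Y$ are the
$\Omega$-linear maps $f:M_\Omega\to\Omega$ that satisfy
$f(\varphi v)=f(v)^{p^e}$.

For $0\leq j<e$ let $P_j\subseteq\cR$ be the $\cO_Y$-span of the
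$p^j$-th powers of sections of $M$. Thus $P_j\cong F^{j*}M$. The sum
$P=\bigoplus_jP_j$ is closed under $p$-th powers. Let $\cR_n$ be the
span of the products of at most $n$ sections of $P$. This is an
exhaustive $\varphi$-stable filtration with $\cR_1=\cO_Y\oplus P$.

\begin{lemma}\label{pbw}
For $n\geq1$, symmetrization gives an exact sequence of locally free
$\cO_Y$--modules
\[
0\longrightarrow\cR_n/\cR_{n-1}\longrightarrow P^{\otimes n}
\longrightarrow C_n\longrightarrow0,
\]
compatible with $\varphi$ and with base change.
\end{lemma}

\begin{proof}
Regard the local basis elements $v_i^{p^j}$ of $P$ as variables. The
monomials of degree at most $n$ in these variables with all exponents
less than $p$ form a basis of $\cR_n$. So $\cR_n/\cR_{n-1}$ is the
quotient of $\Sym^nP$ by the monomials having an exponent at least
$p$. Symmetrization sends a monomial with exponents $a_1,a_2,\dots$ to
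$a_1!\,a_2!\cdots$ times the sum of the corresponding orbit of basis
tensors. This factor is nonzero exactly when all exponents are less
than $p$, and distinct monomials give disjoint orbits.
\end{proof}

\section{A family of vector bundles associated to a matrix
factorization}

Fix a power $q\geq4$ of $p$ and an element
$\lambda\in\FF_q\setminus\{0,1\}$. Put $Q=q^2$ and $\kappa=\FF_Q$. In
this section and the next we work over $\kappa$. Let
$h(y)=y(y-1)(y-\lambda)$, let $t$ be a second variable, and set
\[
\Phi(y)=\begin{pmatrix}
y(t-1)(t-\lambda)& y(y-t)(t-1)\\
(yt-\lambda)(t-\lambda)& -y(t-1)(t-\lambda)
\end{pmatrix}.
\]
This matrix has trace zero, and the identity
\[
y(t-1)(t-\lambda)+(y-t)(yt-\lambda)=t(y-1)(y-\lambda)
\]
shows that $\Phi(y)^2=h(y)h(t)$. Multiplying out, one finds
$\Phi(y)\Phi(w)=(t-1)(t-\lambda)\Psi(y,w)$, where $\Psi$ has the
entries
\begin{equation}\label{Psi}
\begin{aligned}
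\Psi_{11}&=y\big(\lambda(w-y)+t(yw-(1+\lambda)w+\lambda)\big),\\
\Psi_{12}&=yw(w-y)(t-1),\\
\Psi_{21}&=\lambda(y-w)(t-\lambda),\\
\Psi_{22}&=w\big(\lambda(y-w)+t(yw-(1+\lambda)y+\lambda)\big).
\end{aligned}
\end{equation}
These have degree at most one in $t$, and $\det\Psi=h(y)h(w)t^2$. Put
\[
\Theta(y)=y^{Q-q-2}\,\Psi(y,y^q),\qquad
\delta=\lambda-(1+\lambda)t.
\]

\begin{lemma}\label{points}
If $\xi_0\in\FF_q\setminus\{0,1,\lambda\}$, then $\Theta(\xi_0)/t$ is
a scalar in $\kappa^\times$. If $\xi_1\in\kappa\setminus\FF_q$, then
$\Theta(\xi_1)/t$ has determinant in $\kappa^\times$ and trace $a+b/t$
with $a\in\kappa$ and $b\in\kappa^\times$.
\end{lemma}

\begin{proof}
We have $\Psi(y,y)=t\,h(y)$, and the trace of $\Psi(y,w)$ at $t=0$ is
$-\lambda(w-y)^2$.
\end{proof}

Let $Y$ be the smooth projective curve whose function field $K$ is
obtained from $\kappa(y)$ by adjoining $(Q-1)$-th roots of $y$, $y-1$
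and $y-\lambda$. It is a geometrically connected Galois cover of the
$y$-line with group $\Gamma\cong(\ZZ/(Q-1))^3$. The cover has
ramification index $Q-1$ over each of $0,1,\lambda,\infty$. It is
\'etale on the complement $Y^\circ$ of these four fibres.

Let $\sigma_0$ be the endomorphism of $K(t)$ that fixes $t$ and is the
$q$-th power map on $K$. Its square $\sigma$ comes from an
endomorphism of $Y\times\PP^1$ over the $t$-line $\PP^1$, which we
also call $\sigma$. On $K(t)^2$ define
\[
\tau_0=y^{q-2}\,\Phi(y)\,\sigma_0,\qquad
\tau=\frac{\tau_0^2}{(t-1)(t-\lambda)}=\Theta(y)\,\sigma.
\]
The operator $\tau$ is $\kappa(t)$-linear and commutes with $\Gamma$.

\begin{proposition}\label{family}
The trivial bundle $\cO^2$ on $Y^\circ\times\PP^1$ extends to a
$\Gamma$-equivariant vector bundle $\cM$ on $Y\times\PP^1$ with the
following properties.
\begin{itemize}
\item[(a)] The operator $\tau$ induces a map
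$\sigma^*\cM\to\cM(Y\times\{\infty\})$ that is an isomorphism outside
$Y\times\{0\}$.
\item[(b)] The $\kappa[t]$--module $H^1(Y\times\mathbb A^1,\cM)^\Gamma$
is free of rank two, and $\tau$ acts on it as multiplication by
$\delta$.
\item[(c)] The restriction of $(\cM,\tau)$ to $Y\times\{1\}$ is an
extension of $(\cO_Y,\sigma)$ by $(\cO_Y,\sigma)$.
\item[(d)] The stabilizer in $\Gamma$ of a geometric point $x$ of $Y$
acts faithfully on the restriction of $\cM$ to $\{x\}\times\PP^1$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\xi\in\{0,1,\lambda,\infty\}$. Put $u=y-\xi$, or $u=1/y$ if
$\xi=\infty$, and choose $z\in K$ with $z^{Q-1}=u$. Write
$y^{q-2}\Phi(y)=u^\nu\Phi_\xi(u)$ and put $\alpha=-q-\nu(q+1)$ and
$\beta=-1-\nu(q+1)$, with $\nu$ as in the following table.
\[
\begin{array}{c|ccc}
\xi&\nu&\alpha&\beta\\ \hline
0&q-2&2-Q&q+1-Q\\
1,\ \lambda&0&-q&-1\\
\infty&-q&Q&Q+q-1
\end{array}
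\]
The matrix $\Phi_\xi$ has entries in $\FF_q(t)[u]$ and trace zero, and
its determinant has a simple zero at $u=0$. Thus $\Phi_\xi(0)$ is
nilpotent and nonzero. In a suitable basis $e_1,e_2$ of $\FF_q(t)^2$
we therefore have
\[
\Phi_\xi=\begin{pmatrix}ua&b\\ uc&-ua\end{pmatrix},
\qquad a,b,c\in\FF_q(t)[u],\quad b(0)c(0)\neq0.
\]
The vectors $e_i$ are fixed by $\sigma_0$. Put $f_1=z^\alpha e_1$ and
$f_2=z^\beta e_2$. The equalities $\nu(Q-1)+q\beta=\alpha$ and
$(\nu+1)(Q-1)+q\alpha=\beta$ give
\begin{equation}\label{good}
\tau_0f_1=az^{q-1}f_1+cf_2,\qquad
\tau_0f_2=bf_1-az^{Q-q}f_2.
\end{equation}

For $x\in Y$ over $\xi$, let $\Lambda_x$ be the span of $f_1,f_2$ over
the local ring of the prime divisor $\{x\}\times\PP^1$. Let
$\cM\subseteq K(t)^2$ be the sheaf of vectors that lie in $\Lambda_x$
along each of these divisors and have regular coordinates along every
other prime divisor. It is a reflexive coherent sheaf on a regular
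surface, hence a vector bundle. It is stable under $\Gamma$ because
$\Gamma$ multiplies $z$ by roots of unity.

(a) On $Y^\circ\times\PP^1$ the claim holds because $\Theta$ has
degree one in $t$ and its determinant is $t^2$ times a unit on
$Y^\circ$. By (\ref{good}) the matrix of $\tau_0$ on $\Lambda_x$ is
invertible, and hence so is the matrix of $\tau$. The claim thus holds
in codimension one, and therefore everywhere.

(b) A vector $g_1e_1+g_2e_2$ with $g_i\in\kappa(y,t)$ lies in
$\Lambda_x$ if and only if $(Q-1)\ord_ug_1\geq\alpha$ and
$(Q-1)\ord_ug_2\geq\beta$. By the table, this says that both orders
are at least $0$ if $\xi\neq\infty$, and at least $2$ if $\xi=\infty$.
So the invariant direct image of $\cM$ is pulled back from the bundle
$\cO(-2\infty)^2$ on the $y$-line. As $|\Gamma|$ is prime to $p$, the
module in (b) consists of the \v Cech classes of $y^{-1}v$ with
$v\in\kappa[t]^2$, the other powers of $y$ being coboundaries. Now
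$\tau(y^{-1}v)=y^{-q-2}\Psi(y,y^q)v$. Hence $\tau$ acts by the
coefficient of $y^{q+1}$ in $\Psi(y,y^q)$. This is the coefficient of
$yw$ in (\ref{Psi}), which is the scalar matrix $\delta$.

(c) At $t=1$ the matrix $\Theta$ is triangular, with diagonal entries
\[
y^{Q-q-1}(y-1)(y-\lambda)^q\quad\text{and}\quad
y^{Q-2}(y-1)^q(y-\lambda).
\]
The stable line extends to a subbundle on $Y$. By (a), $\tau$ induces
an isomorphism $\sigma^*\mathcal L\to\mathcal L$ when $\mathcal L$ is
this subbundle or the quotient. Both diagonal entries are $(Q-1)$-th
powers in $K$, so $\mathcal L$ has a nonzero rational section fixed by
$\tau$. Its divisor equals $Q$ times itself, so the section
trivializes $\mathcal L$.

(d) The stabilizer is trivial on $Y^\circ$. Elsewhere it acts on $z$
by a faithful character, and on $f_1$ by the $\alpha$-th power of this
character. In each case $\alpha$ is prime to $Q-1$.
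\end{proof}

Let $\overline K$ be an algebraic closure of $K$. The formulas above
define $\tau_0$ and $\tau$ on $\overline K(t)^2$, and neither operator
decreases the order of vanishing at $t=0$.

\begin{lemma}\label{nilpotent}
If $v\in\overline K(t)^2$ and $\tau^nv$ tends to zero $t$-adically,
then $v=0$.
\end{lemma}

\begin{proof}
The condition is equivalent to $\tau_0^nv\to0$. The vectors that
satisfy it form a $\tau_0$-stable $\overline K(t)$-subspace $\ell$.
This subspace is proper, since
\[
\tau_0\binom{y}{\lambda}\equiv
\lambda y^{q-2}(y^q-y)\binom{y}{\lambda}\pmod t.
\]
Suppose that $\ell$ is a line. It is stable under the automorphisms of
$\overline K$ over $\FF_q(y)$, so it is defined over
$\FF_q(y^{1/q^j},t)$ for some $j$. The equality
$\ell=\Phi(y)\sigma_0(\ell)$ allows us to lower $j$ to $0$. Thus
$\ell$ is spanned by a vector $v(y)$ with coprime entries in
$\FF_q(t)[y]$, say of degree $d$. As $\Phi^2$ is scalar, we have
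$\Phi(y)v(y)=r(y)v(y^q)$ for some $r\neq0$, and $r$ is a polynomial in
$y$ by coprimality. Hence $qd\leq d+2$, which forces $d=0$. But then
$r(y)^2=h(y)h(t)$, which is impossible because $h$ has degree three.
\end{proof}

\section{A family of affine spaces over a projective curve}

The operator $\tau$ acts linearly on the finite-dimensional
$\kappa(t)$-vector space $H^1(Y_{\kappa(t)},\cM)$. Choose an
irreducible polynomial $g\in\kappa[t]$, prime to $t(t-1)\delta$, such
that all nonzero eigenvalues of this action are units at every place
above $g$. Only finitely many places are excluded by these conditions.
Put
\[
s=\delta g,\qquad m=\deg s+1,\qquad A=\kappa[t,1/s],\qquad
\varphi=\tau^m/s,\qquad p^e=Q^m.
\]
Note that $s(0)\neq0$ and $s(1)\neq0$. Let $M$ be the restriction of
$\cM$ to $Y\times\Spec A$, regarded as a quasi-coherent sheaf on $Y$.
The map $\varphi:M\to M$ is $p^e$-linear over $\cO_Y$ and linear over
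$A$. Our choices have the following two consequences.
\begin{itemize}
\item[(I)] No eigenvalue of $\varphi$ on
$H^1(Y,M)\otimes_A\kappa(t)$ is a root of unity, because the nonzero
eigenvalues have poles above $g$.
\item[(II)] On $H^1(Y,M)^\Gamma\cong A^2$, the map $\varphi$ is
multiplication by $\delta^{m-1}/g$, a nonconstant unit of $A$.
\end{itemize}
We apply \S\ref{algebra} to $(M,\varphi)$ and put $U=\Spec\cR(M)$. The
group $\Gamma$ acts on $U$, compatibly with its action on $Y$.

\begin{lemma}\label{smooth}
The $\cO_Y$--module $M$ is locally free. The morphism $U\to Y$ is
smooth, affine and of finite type, and its geometric fibres are vector
groups of positive dimension. In particular $U$ is a smooth,
geometrically connected, quasi-projective variety.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the divisor of poles of $t^m/s$ on $\PP^1$. Its
support is the complement of $\Spec A$. By Proposition
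\ref{family}(a), $\varphi$ gives a map
$\sigma^{m*}\cM\to\cM(Y\times\Sigma)$ that is an isomorphism near
$Y\times\Sigma$. Let $M_i$ be the direct image on $Y$ of
$\cM(Y\times i\Sigma)$, so that $M=\bigcup_iM_i$. Choose $i_0$ such
that the higher direct images vanish for $i\geq i_0$. For these $i$
the quotient $M_{i+1}/M_i$ is the direct image of a vector bundle on
$Y\times\Sigma$. It is therefore a vector bundle on $Y$, and $\varphi$
induces isomorphisms
\[
F^{e*}(M_{i+1}/M_i)\cong M_{i+2}/M_{i+1}.
\]
It follows that $M$ is locally free, and that it is generated by
$M_{i_0+1}$ under $\cO_Y$ and $\varphi$. So $U\to Y$ is flat and of
finite type.

At a geometric point $\Spec\Omega\to Y$, the fibre $M_\Omega$ is
finitely generated over the twisted polynomial ring $\Omega[\varphi]$,
which is a left and right principal ideal domain. Its torsion
submodule has finite dimension over $\Omega$ and is stable under $A$.
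This submodule is zero, since $M_\Omega$ is free over
$\Omega\otimes_\kappa A$. So $M_\Omega$ has a basis $v_1,\dots,v_d$
over $\Omega[\varphi]$ with $d\geq1$, and
$\cR_\Omega=\Omega[v_1,\dots,v_d]$.
\end{proof}

In these coordinates $P_\Omega$ is the space of additive polynomials.
Although $U$ is affine over $Y$, it contains many complete curves. Let
$Z_j\subseteq U$ be the closed subgroup scheme defined by $t^jM$.

\begin{lemma}\label{dense}
The schemes $Z_1\subseteq Z_2\subseteq\cdots$ are proper and
geometrically connected, and their union is dense in $U$. Moreover
$H^0(Y,P^{\otimes n})=0$ for all $n\geq1$.
\end{lemma}

\begin{proof}
The scheme $Z_j=\Spec\cR(M/t^jM)$ is finite and flat over $Y$. At a
geometric point of $Y$ over the point $\xi_0$ of Lemma \ref{points},
the map $\varphi$ is divisible by $t$, hence nilpotent modulo $t^j$.
The fibre of $Z_j$ there is a single point. Every geometric connected
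component of $Z_j$ meets this fibre, so there is only one.

Suppose that the subgroup $G=\bigcup_jZ_j(\overline K)$ is not dense
in the geometric generic fibre of $U$. The quotient by its closure is
a nontrivial connected unipotent group, so a nonzero additive
polynomial vanishes on $G$. The group $G$ is stable under the scalars
$\FF_{p^e}^\times$, which act on the summands $P_i\otimes\overline K$
by distinct characters. We may therefore take the polynomial in one
summand. Raising it to a power of $p$, we obtain a nonzero
$v\in M_{\overline K}$ that vanishes on $G$.

The space $M_{\overline K}/t^j$ is the direct sum of a part on which
$\varphi$ is nilpotent and a part with a basis of $\varphi$-fixed
vectors. The coordinate functions of this basis are points of
$Z_j(\overline K)$. So $v$ lies in the nilpotent part for every $j$,
that is, $\varphi^nv\to0$ $t$-adically. As $s(0)\neq0$, this
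contradicts Lemma \ref{nilpotent}. Hence $G$ is dense.

The $n$-fold fibre powers of the $Z_j$ over $Y$ are proper and
connected for the same reason as $Z_j$. Their union is dense in the
$n$-fold fibre power of $U$, since it contains $G^n$. A global section
of $P^{\otimes n}$ is a function on this variety that vanishes on the
zero section. It therefore vanishes at every point of the fibre powers
of the $Z_j$, and so it is zero.
\end{proof}

The next proposition is what rules out unwanted Artin--Schreier
covers.

\begin{proposition}\label{tensor}
For $n\geq2$ the group $H^1(Y,P^{\otimes n})$ has no nonzero
$\varphi$-periodic element.
\end{proposition}

\begin{proof}
The sheaf $P_j=F^{j*}M$ has the same description as $M$, except that
in $\Theta$ and $s$ the coefficients of the powers of $t$ are raised
to the $p^j$-th power. Lemma \ref{points} and Proposition
\ref{family}(c) carry over at once. So does (I), because the power
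maps $M\to P_j$ and $P_j\to M$ are $\FF_p[t]$-linear and both of their
composites are $\varphi$.

It is enough to treat a summand
$N=P_{j_1}\otimes\cdots\otimes P_{j_n}$. Write $t_i$, $s_i$ and
$\Theta_i$ for the variable, the polynomial and the matrix of the
$i$-th factor. Then $N$ is a vector bundle on $Y\times\Spec B$, where
\[
B=\kappa[t_1,\dots,t_n][1/s_1(t_1),\dots,1/s_n(t_n)].
\]
The $B$--module $H=H^1(Y,N)$ is finitely generated, and $\varphi$ acts
$B$-linearly on it. As $Y$ is a curve, the functor $H^1(Y,-)$ is right
exact, and the formation of $H$ commutes with base change. Fix
$r\geq1$.

We first show that the kernel of $\varphi^r-1$ on $H$ is torsion. Let
$\mathfrak q=(t_2-1,\dots,t_n-1)$, a prime of $B$ with residue field
$\kappa(t_1)$. By Proposition \ref{family}(c), the fibre of $N$ at
$\mathfrak q$ has a finite $\varphi$-stable filtration whose graded
pieces are copies of $P_{j_1}\otimes\kappa(t_1)$, with $\varphi$
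multiplied by an element of $\kappa^\times$. By (I), $\varphi^r-1$ is
surjective on $H^1$ of each piece, and hence on the fibre of $H$ at
$\mathfrak q$. By Nakayama's lemma it is surjective on
$H_{\mathfrak q}$. So it is bijective on $H\otimes_B\Frac B$, as
required.

Suppose now that the kernel is nonzero. Since $B$ is factorial, it
contains a nonzero element killed by a prime element $b\in B$. By
Lemma \ref{dense} we have $H^0(Y,N)=0$, so the $b$-torsion of $H$ is
$H^0(Y,N/bN)$. Let $L$ be an algebraic closure of $\Frac(B/bB)$. We
obtain a nonzero section $v$ of the bundle $N_L$ on the curve $Y_L$
with $\varphi^rv=v$.

Choose $x_0,x_1\in Y(\overline\kappa)\subseteq Y(L)$ over the points
$\xi_0,\xi_1$ of Lemma \ref{points}. After replacing $r$ by a
multiple, we may assume that both are fixed by $\sigma^{mr}$. At
either point we have $\ord v=\ord\varphi^rv\geq p^{er}\ord v$, so $v$
does not vanish there. Put $\gamma_i=t_i^m/s_i(t_i)\in L$. Evaluating
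the equation $\varphi^rv=v$ shows that the matrix
\begin{equation}\label{eigen}
\bigotimes_{i=1}^n\big(\Theta_i(x)^m/s_i(t_i)\big)^r
\end{equation}
has the eigenvalue $1$, both for $x=x_0$ and for $x=x_1$.

For $x=x_0$, Lemma \ref{points} turns this into the relation
\begin{equation}\label{product}
\gamma_1\cdots\gamma_n\in\overline\kappa^{\,\times}.
\end{equation}
In particular no $t_i$ is zero in $L$. The field $L$ has transcendence
degree $n-1$ and is algebraic over $\kappa(\gamma_1,\dots,\gamma_n)$.
Therefore $\gamma_1,\gamma_3,\dots,\gamma_n$ are algebraically
independent. Choose a valuation of $L$ that is trivial on
$\overline\kappa(\gamma_3,\dots,\gamma_n)$ and has $\val\gamma_1>0$.
By (\ref{product}) we have $\val\gamma_2<0$. The only zero of the
rational function $t^m/s_i(t)$ on $\PP^1$ is $t=0$, so
\[
\val t_1>0,\qquad \val t_i\leq0\quad(i\geq2).
\]

For $x=x_1$, the eigenvalue $1$ of (\ref{eigen}) has the form
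$\prod_i(\gamma_i\mu_i^m)^r$, where $\mu_i$ is an eigenvalue of
$\Theta_i(x_1)/t_i$. Together with (\ref{product}) this gives
$\sum_i\val\mu_i=0$. We apply Lemma \ref{points} again. For $i\geq2$
the matrix $\Theta_i(x_1)/t_i$ has unit determinant and integral
trace, so $\val\mu_i=0$. For $i=1$ it has unit determinant and a trace
of negative valuation, so $\val\mu_1\neq0$. This is a contradiction.
\end{proof}

\begin{theorem}\label{cohomology}
We have $H^0(U,\cO_U)=\kappa$. The space $H^1(U,\cO_U)^\Gamma$ has no
nonzero $F$-periodic element, but it contains a subspace of infinite
dimension on which $F^e$ is bijective.
\end{theorem}

\begin{proof}
We have $H^i(U,\cO_U)=H^i(Y,\cR)$, with $F^e$ acting as $\varphi$. By
Lemmas \ref{pbw} and \ref{dense}, the sheaf $\cR_n/\cR_{n-1}$ has no
nonzero global section for $n\geq1$. This proves the first claim. It
also shows that $H^1(Y,\cR)$ is the increasing union of the subspaces
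$H^1(Y,\cR_n)$, with successive quotients $H^1(Y,\cR_n/\cR_{n-1})$. In
particular it contains $H^1(Y,M)^\Gamma$, and the last claim follows
from (II).

For $n\geq2$ we have an exact sequence
\[
0\longrightarrow H^0(Y,C_n)\longrightarrow H^1(Y,\cR_n/\cR_{n-1})
\longrightarrow H^1(Y,P^{\otimes n}).
\]
The group on the right has no nonzero periodic element by Proposition
\ref{tensor}. The group on the left embeds in $C_n\otimes\overline K$.
The degree of polynomials in $v_1,\dots,v_d$ gives gradings on
$P_{\overline K}^{\otimes n}$ and on its quotient
$C_n\otimes\overline K$. All degrees are positive and $\varphi$
multiplies them by $p^e$, so this group has no nonzero periodic
element either.

A periodic element of $H^1(Y,\cR)^\Gamma$ therefore lies in
\[
H^1(Y,\cR_1)^\Gamma=H^1(Y,\cO_Y)^\Gamma\oplus
\bigoplus_jH^1(Y,P_j)^\Gamma.
\]
The first summand is $H^1(\PP^1,\cO)=0$. The power map $P_j\to M$ is
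injective on periodic classes, because $\varphi$ factors through it.
Finally, $H^1(Y,M)^\Gamma$ has no nonzero periodic element by (II).
\end{proof}

\section{The passage to a simply connected variety}

We now work over $k$. The K\"unneth formula for $\pi_1$ fails for
general open varieties in characteristic $p$, but it holds in the
presence of enough proper subschemes.

\begin{lemma}\label{kunneth}
Let $U$ and $S$ be smooth connected varieties over $k$ and let
$u_0\in U(k)$. Suppose that the connected proper closed subschemes of
$U$ containing $u_0$ have dense union. Then
$\pi_1(U\times S)\to\pi_1(U)\times\pi_1(S)$ is an isomorphism.
\end{lemma}

\begin{proof}
The map is surjective because of the inclusions of the two factors.
Let $\eta$ be the generic point of $U$, let $\bar\eta$ be a geometric
point over it, and let $s_0\in S(k)$. The group $\pi_1(U\times S)$ is
a quotient of $\pi_1(S_\eta)=\pi_1(S_{\bar\eta})\rtimes\pi_1(\eta)$,
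and the second factor maps into $\pi_1(U\times\{s_0\})$. So the kernel
of $\pi_1(U\times S)\to\pi_1(U)$ is the image of
$\pi_1(S_{\bar\eta})$. We must show that this image injects into
$\pi_1(S)$. It suffices to prove that every torsor $E$ on $U\times S$
under a finite group has a restriction to $S_{\bar\eta}$ that is
pulled back from $S$.

Let $E_0$ be the restriction of $E$ to $\{u_0\}\times S$, and let
$I\to U\times S$ be the finite \'etale scheme of torsor isomorphisms
from $E$ to the pullback of $E_0$. If $u\in U(k)$ lies with $u_0$ on a
connected proper subscheme, the K\"unneth formula for that subscheme
shows that $I$ has a section over $\{u\}\times S$. Such points $u$ are
dense.

The connected components of $I_{\bar\eta}$ are defined over a finite
extension of $k(U)$. By \cite[9.7.7]{EGA} there is therefore a variety
$U'$, dominant and quasi-finite over $U$, such that $I\times_UU'$ is a
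disjoint union of open and closed subschemes $I_a$ with geometrically
connected fibres over $U'$. Some point $u'\in U'(k)$ maps to one of
the points $u$ above. The section over $\{u'\}\times S$ is a connected
component of the fibre, so one $I_a$ has degree one over $U'\times S$.
Hence $I$ has a section over $S_{\bar\eta}$.
\end{proof}

Embed $\kappa$ in $k$, and from now on write $Y$ and $U$ for the base
changes to $k$ of the varieties of Section 4. By Proposition
\ref{family}(d), the points of $U$ with nontrivial stabilizer in
$\Gamma$ lie in proper closed subsets of finitely many fibres of
$U\to Y$. Their complement $U^\circ$ is thus obtained by removing a
closed set of codimension at least two. Put $W=U^\circ/\Gamma$. This
is a smooth connected quasi-projective variety of dimension at least
two, with $H^0(W,\cO_W)=k$.

\begin{proposition}\label{W}
The variety $W$ has the following properties.
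\begin{itemize}
\item[(a)] $H^1(W,\cO_W)$ contains a subspace of infinite dimension on
which $F^e$ is bijective.
\item[(b)] The abelianization of $\pi_1(W)$ is $\Gamma$.
\item[(c)] $\pi_1(W\times W)=\pi_1(W)\times\pi_1(W)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $H_0$ be the $\kappa$-vector space of invariant classes in Theorem
\ref{cohomology}. Then $H^1(U,\cO_U)^\Gamma=k\otimes_\kappa H_0$, and
$F^e(a\otimes c)=a^{p^e}\otimes\varphi(c)$. This space injects into
$H^1(U^\circ,\cO)^\Gamma=H^1(W,\cO_W)$, which gives (a).

(b) Suppose that $\sum_ia_i\otimes c_i\in k\otimes H_0$ is fixed by
$F$, and that it is written with the least possible number of terms.
Then the $c_i$ and the $\varphi(c_i)$ have the same $\kappa$-span. So
$\varphi$ permutes this finite set, and the span is zero by Theorem
\ref{cohomology}. As $|\Gamma|$ is prime to $p$ and
$\pi_1(U^\circ)=\pi_1(U)$, we get
\[
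H^1_{\text{\'et}}(W,\ZZ/p)=H^1_{\text{\'et}}(U,\ZZ/p)^\Gamma=0.
\]
A connected cyclic \'etale cover of $W$ therefore has degree $n$ prime
to $p$. It is trivial on the geometric generic fibre of
$W\to Y/\Gamma=\PP^1$, which is an affine space. So it is obtained by
adjoining an $n$-th root of some $f\in k(y)$. Since $U^\circ\to Y$ is
smooth and surjective, the divisor of $f$ on $Y$ is divisible by $n$.
Up to an $n$-th power we thus have
$f=y^{n_1}(y-1)^{n_2}(y-\lambda)^{n_3}$, where $n$ divides each
$n_i(Q-1)$. Hence $f$ is an $n$-th power in $k(Y)$, and the cover is a
quotient of $U^\circ\to W$.

(c) By Lemma \ref{dense}, the variety $U$ satisfies the hypothesis of
Lemma \ref{kunneth}, with $u_0$ on the zero section. So the K\"unneth
formula holds for $U\times U$, and by purity for
$U^\circ\times U^\circ$. It passes to the quotient by the free action
of $\Gamma\times\Gamma$.
\end{proof}

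\begin{proof}[Proof of Theorem \ref{main}]
Let $W^{[2]}$ be the Hilbert scheme of subschemes of length two of
$W$. In every characteristic it is a smooth connected quasi-projective
variety, and its universal family is the blowup $T$ of $W\times W$
along the diagonal. The map $f:T\to W^{[2]}$ is finite and flat of
degree two. It is invariant under the involution $\iota$ of $T$ that
exchanges the factors.

Choose a base point $z$ on the exceptional divisor. It is fixed by
$\iota$ and is the only point in its fibre under $f$. So $f$ does not
factor through a connected \'etale double cover, and
$\pi_1(T)\to\pi_1(W^{[2]})$ is surjective. By purity and Proposition
\ref{W}(c),
\[
\pi_1(T)=\pi_1(W\times W)=\pi_1(W)\times\pi_1(W),
\]
and $\iota$ exchanges the two factors. These commuting subgroups
therefore have the same image in $\pi_1(W^{[2]})$. It follows that
$\pi_1(W^{[2]})$ is an abelian quotient of $\pi_1(W)$, hence a
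quotient of $\Gamma$ by Proposition \ref{W}(b).

Let $X$ be the universal \'etale cover of $W^{[2]}$. It is finite of
degree prime to $p$ over $W^{[2]}$. Thus $X$ is smooth, connected and
quasi-projective, and $\pi_1(X)=1$. All global functions on $T$ are
constant, so the same is true on $W^{[2]}$ and on its finite cover
$X$.

Let $p_1,p_2:T\to W$ be the projections and consider
\[
\theta=\operatorname{Tr}_f\circ\,p_1^*:
H^1(W,\cO_W)\longrightarrow H^1(W^{[2]},\cO).
\]
On functions we have $f^*\operatorname{Tr}_f=1+\iota^*$, so the trace
commutes with $p$-th powers and $\theta$ commutes with $F$. We also
get $f^*\theta(c)=p_1^*c+p_2^*c$. For $w\in W(k)$, the restriction of
this class to $(W\setminus\{w\})\times\{w\}\subseteq T$ is the
restriction of $c$ to $W\setminus\{w\}$. As $\dim W\geq2$, this shows
that $\theta$ is injective. Pullback from $W^{[2]}$ to $X$ is
injective as well, since the degree is prime to $p$.

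By Proposition \ref{W}(a), $H^1(X,\cO_X)$ therefore contains a
subspace of infinite dimension on which $F^e$ is bijective. Lemma
\ref{extension} completes the proof.
\end{proof}

Hartshorne and Speiser \cite[Thm.~1.12]{HS} proved that the stable
part $\bigcap_nF^n(H)$ of a Frobenius action on an Artinian module $H$
has finite dimension, over a local ring with perfect coefficient
field. This applies to local cohomology supported at a maximal ideal.
For other supports the conclusion can fail.

\begin{corollary}\label{local}
There are a finitely generated normal graded domain $R$ over $k$ and a
homogeneous ideal $I$ such that the natural Frobenius action on
$H^2_I(R)$ has no nonzero fixed element, while
$\bigcap_nF^n(H^2_I(R))$ has infinite dimension over $k$.
\end{corollary}

\begin{proof}
Let $R$ be the homogeneous coordinate ring of a projectively normal
compactification of $X$, and let $I\subseteq R_+$ define the boundary.
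Then $H^2_I(R)=\bigoplus_{n\in\ZZ}H^1(X,\cO_X(n))$. Frobenius
multiplies degrees by $p$, so a fixed element lies in $H^1(X,\cO_X)$,
and it is zero because $\pi_1(X)=1$. The subspace found in the proof
of Theorem \ref{main} lies in the stable part.
\end{proof}

The $D_X$--modules of Theorem \ref{main} have abelian monodromy, so by
Kindler's theorem \cite{Ki} they are not regular singular. They do not
decide the variant of Esnault's question for regular singular modules
and the tame fundamental group \cite[Questions 3.1]{Es}. They are also
reducible, and we have made no attempt to keep the dimension of $X$
small.

\medskip

\emph{Open Question.} Does the conclusion of Theorem \ref{main} hold
for some surface? Can a smooth simply connected variety in
characteristic $p$ carry a simple $\cO$-coherent $D$--module of rank
greater than one?

\end{document}
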